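\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\kk}{\Bbbk}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Elliptic curves and the growth of Artin functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rond showed that an Artin function over a power series ring can grow at least quadratically. We prove that in three or more variables, over any field, it can exceed any prescribed function. The same holds for the monomial $XY$ over a suitable non-reduced ring. Then we show, in characteristic zero, that for equations with polynomial coefficients the Artin functions have primitive recursive bounds and can outgrow any given primitive recursive function. Finally, in two variables and characteristic zero, we prove that every Artin function is bounded by an iterated exponential, and that no single polynomial bounds them all asymptotically.
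\end{abstract}
\maketitle

\section{Introduction}

We start from the definition of the function studied in this paper.

\begin{definition}
Let $(A,\m)$ be a Noetherian local ring and $f$ a finite system of polynomials in $A[X_1,\dots,X_n]$. The \emph{Artin function} of $f$ is the least function $\beta_f:\N\to\N$, if there is one, with the following property: if $u\in A^n$ and $f(u)\equiv0 \bmod \m^{\beta_f(i)+1}$, then $f$ has a zero in $A^n$ congruent to $u$ modulo $\m^{i+1}$.
\end{definition}

This function is non-decreasing and depends only on the ideal $(f)$. Its existence is the strong approximation theorem:

\begin{theorem}\cite{Ar}\cite{PP}
If $A$ is complete, every system has an Artin function.
\end{theorem}

The problem of estimating $\beta_f$ goes back to Artin (see the introduction of \cite{Ro4}). Put $\OO_N=\kk[[T_1,\dots,T_N]]$, where $\kk$ is a field. For $N=1$, Greenberg \cite{Gr} gave an affine bound. In \cite{Ro1}, Rond proved that the Artin function of $X_1X_2-X_3X_4$ is at least $i^2-1$ when $N\geq3$ (Th\'eor\`eme 5.1). He also proved that monomials over a reduced complete local ring have affine bounds (Th\'eor\`eme 6.2; see also \cite{Di}). A quadratic lower bound for $N=2$ is given in \cite{Ro2}. The survey \cite{Ro5} records that no example of faster than quadratic growth was known, and we know of no later one.

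The known general upper bounds concern systems whose coefficients are polynomials in $T$. Lascar \cite{La} obtained a recursive bound. For $N=2$, Rond obtained doubly exponential bounds for binomial ideals \cite{Ro3} and for isolated singularities \cite{Ro4}.

Our main result is that the quadratic lower bound can be replaced by an arbitrary function: \emph{for every field $\kk$, every $N\geq3$ and every $g:\N\to\N$, there is a polynomial $f$ over $\OO_N$ with $\beta_f(i)\geq g(i)$ for all $i$} (Theorem \ref{main}). The degree of $f$ and its number of unknowns are bounded by an absolute constant.

After some reductions, we show in the third section that one fixed system, built from an elliptic curve, controls membership in all the powers of the ideal $(x,y)$. The use of multiplication on an elliptic curve to produce rigid solutions comes from Denef's work on Hilbert's tenth problem \cite{De}. The main theorem is proved in the fourth section. In the fifth we deduce that, without reducedness, no bound at all holds for the monomial $XY$ (Theorem \ref{monomial}).

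The last two sections are in characteristic zero. The sixth treats coefficients that are polynomials in $T$. Exponential growth occurs for $N=4$, and as $N$ varies every primitive recursive function is exceeded (Theorem \ref{ack}). This is optimal (Proposition \ref{pr}). The seventh shows that the hypothesis $N\geq3$ of the main theorem cannot be weakened: for $N=2$ and arbitrary coefficients, $\beta_f$ is bounded by an iterated exponential (Theorem \ref{upper}). We also give examples in two variables with $\beta_f(i)\geq i^r$ for large $i$, for any $r$ (Theorem \ref{lower}).

Throughout, $\m$ is the maximal ideal of the ring under consideration and $\ord$ is the $\m$-adic order. The word ``close'' refers to the $\m$-adic topology.

\section{Reductions}

For $M\geq1$, the inequality $\beta_f(i)\geq M$ means that some $u$ satisfies $f(u)\equiv0\bmod\m^M$ and is congruent modulo $\m^{i+1}$ to no zero of $f$. We call such a $u$ a \emph{witness}.

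\begin{lemma}\label{red}
Let $A=D[[x,y]]$, with $D$ a complete regular local ring. None of the following operations decreases the Artin function of a system:
\begin{enumerate}
\item[(i)] extending scalars to a power series ring over $A$;
\item[(ii)] adjoining a solvable system in new unknowns;
\item[(iii)] introducing new unknowns for monomials, so as to make all degrees at most $2$;
\item[(iv)] replacing two equations $f_1,f_2$ by $f_1^2-xf_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i)--(iii) a witness extends to an approximate solution of the same precision. A zero near the extension would give a zero near the witness, by setting the new variables to $0$ or forgetting the new unknowns. In (iv) the zeros are unchanged, by parity of the $x$-adic valuation, and approximate solutions keep their precision.
\end{proof}

\begin{lemma}\label{primes}
Let $I,\p_1,\dots,\p_r$ be ideals of $\OO_N[X]$ with $\p_1\cdots\p_r\subset I\subset\bigcap\p_j$. Then $\beta_I+1\leq\sum_j(\beta_{\p_j}+1)$.
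\end{lemma}

\begin{proof}
Since $\ord$ is a valuation, $\ord I(u)\geq\sum_j(\beta_{\p_j}(i)+1)$ implies $\ord\p_j(u)\geq\beta_{\p_j}(i)+1$ for some $j$. A zero of $\p_j$ is a zero of $I$.
\end{proof}

We use two conventions in writing systems over $A$. A congruence, or a condition $G\in(H_1,\dots,H_s)$, stands for an equation $G=\sum H_jU_j$ with new unknowns $U_j$. Unknowns and equations in a finite free $A$-algebra stand for their coordinates in a basis.

\section{The cone over an elliptic curve and the powers of $(x,y)$}

Let $(D,\m_D)$ be a complete regular local ring of positive dimension, let $0\neq\tau\in\m_D$, and let $R=D[[x,y]]$. Put
$$F=w^3+x^3+y^3\ \text{ if $3$ is invertible in $D$},\qquad F=w^3-x^2w-xy^2\ \text{ otherwise}.$$
Then $F=0$ is a smooth plane cubic $E$ over $D$. It has a flex defined over $D$, which we take as origin, and the line $y=0$ meets each geometric fibre in three distinct points.

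Let $C=R[w]/(F)$ and $\n=(x,y,w)C$. We have $C=\prod_jC_j$, where $C_j=H^0(E,\OO_E(j))$ is the module of forms of degree $j$ modulo $F$. The $\n$-adic order is a valuation on $C$, and $\n^j\cap R=(x,y)^j$. In this section $G_j$ denotes the component of degree $j$ of $G\in C$.

\begin{definition}
A \emph{frame} is a triple $(P,Q,S)$ of elements of $\n$ such that $F(P,Q,S)=0$ and the ideal $(P,Q)$ has height $2$.
\end{definition}

The height condition holds as soon as $(P,Q)$ has finite colength in $C/\m_DC$. We need the following extension theorem.

\begin{theorem}\cite[Proposition 6.2]{GLL}\label{ext}
Let $\XX$ be a Noetherian regular integral scheme and $\mathcal Y\to\XX$ a proper morphism none of whose geometric fibres contains a rational curve. Then every rational section extends to a section.
\end{theorem}

\begin{proposition}\label{key}
Let $(P,Q,S)$ be a frame and let $d$ be the order of $P$ in $C/\m_DC$. Then $d$ is finite, and:
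\begin{enumerate}
\item[(i)] $P,Q,S\in\n^d$, and $P_d,Q_d$ have no common zero on $E$.
\item[(ii)] For every $G\in\n^d$ we have $\n^{2d+1}\subset(P+\tau G,Q)$.
\item[(iii)] If $d$ is invertible in $D$, then for every $G\in C$
$$G\in\n^d\iff P^3\in(P+\tau G,Q).$$
\end{enumerate}
\end{proposition}

We call $d$ the \emph{degree} of the frame.

\begin{proof}
(i) Let $\XX$ be the blow-up of $\n$. Its exceptional divisor is $E$, which is a regular Cartier divisor containing all the closed points of $\XX$. Hence $\XX$ is regular. By Theorem \ref{ext}, the rational map $(P:Q:S)$ from $\XX$ to $E$ is a morphism, so the ideal $(P,Q,S)\OO_\XX$ is invertible. By the height condition its divisor is $eE$ for some $e\geq1$. Thus $P,Q,S\in\n^e$, and $(P_e:Q_e:S_e)$ has no base point and defines a morphism $\phi:E\to E$.

As $\phi^*\OO_E(1)=\OO_E(e)$, this morphism has degree $e$ on each fibre. In particular $P_e$ and $Q_e$ are nonzero modulo $\m_D$, and $e=d$. They have no common zero because $F$ is monic in $w$.

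(ii) Put $H=P+\tau G$. Modulo $\m_D$ we have $H_d=P_d$, and $F,P_d,Q_d$ is a regular sequence of degrees $3,d,d$. The quotient by this sequence vanishes in degrees $>2d$. Hence $\n^{2d+1}=(H,Q)\n^{d+1}+\m_C\n^{2d+1}$, and Nakayama's lemma applies.

(iii) The direct implication follows from (ii). Conversely, suppose that $P^3\in(H,Q)$ and that $G$ has $\n$-adic order $m<d$. The initial form of $H$ is then $\tau G_m$. Write the divisors of $P,Q,H$ on $\XX$ as
$$dE+P^*,\qquad dE+Q^*,\qquad mE+H^*.$$
The traces of $P^*,Q^*,H^*$ on $E$ are defined by $P_d,Q_d,\tau G_m$. By (i), $P^*\cap Q^*$ has no closed point, so it is empty. Since $P^3\in(H,Q)$, we get an inclusion of sets
$$H^*\cap Q^*\subset Z:=E\cap Q^*.$$

As $d$ is invertible, $\phi$ is separable on each fibre, hence \'etale by the Hurwitz formula. So $Z=\phi^{-1}\{y=0\}$ is finite \'etale of degree $3d$ over $D$, and in particular regular. Let $z$ be a closed point of $Z$. It lies on $H^*$, because $\tau$ vanishes at $z$. By Krull's theorem $H^*\cap Q^*$ has codimension at most $2$ at $z$, while $Z$ is irreducible of codimension $2$ there. Therefore $H^*$ contains the component of $Z$ through $z$.

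This holds for every $z$, so $Z\subset H^*$. On the generic fibre of $E$, the nonzero form $G_m$ thus vanishes at $3d$ distinct geometric points. It has at most $3m$ zeros, a contradiction.
\end{proof}

There are frames of every square degree $d=m^2\geq1$. Indeed $\OO_E(1)$ is symmetric and $D$ is local, so $[m]^*\OO_E(1)\simeq\OO_E(d)$. Multiplication by $m$ is therefore given by three elements of $C_d$ without common zero. They form a frame, which we call \emph{standard}.

\begin{corollary}\label{cert}
There is a system $\Sigma(G,W)$ over $R$, where $W$ is a tuple of unknowns, with the following property. For every $n$ and every $G^\circ\in(x,y)^n$ there is a solution $(G^\circ,W^\circ)$ such that every sufficiently close solution $(G,W)$ satisfies $G\in(x,y)^n$. The size and degree of $\Sigma$ are bounded by an absolute constant, and $0$ is a solution.
\end{corollary}

\begin{proof}
With unknowns $P,Q,S\in C$ and $L\in R$, take
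$$P,Q,S\in\n,\qquad F(P,Q,S)=0,\qquad P^3\in(P+\tau LG,Q).$$
Choose a square $d\geq n$ invertible in $D$. The standard frame of degree $d$ and $L=x^{d-n}$ give a solution with $G=G^\circ$. In a close solution, $P$ and $Q$ have the same initial forms modulo $\m_D$ as in the standard frame. So $(P,Q,S)$ is again a frame of degree $d$, and $LG\in\n^d$. The coefficient of $x^{d-n}$ in $L$ is nonzero, whence $G\in\n^n\cap R$.
\end{proof}

\section{Artin functions of arbitrary growth}

\begin{theorem}\label{main}
Let $A$ be a ring of formal power series in at least two variables over a complete discrete valuation ring, for instance $A=\OO_N$ with $N\geq3$. For every $g:\N\to\N$ there is a polynomial $f$ over $A$ such that
$$\beta_f(i)\geq g(i)\qquad\text{for all }i\in\N.$$
The degree of $f$ and its number of unknowns are bounded by an absolute constant.
\end{theorem}

By Lemma \ref{red}, it is enough to construct a system of bounded size and degree over $R=D[[x,y]]$, where $D$ is a complete discrete valuation ring with uniformizer $t$. The idea is to find a system with a parameter $\xi\in D$ such that a finite jet of a solution can force the exact value of $\xi$. We then take $\xi$ extremely close to these forced values. They will be values at $t$ of divisors of $1-s^n$. Such divisors are also used to approximate power series in \cite{Dem}.

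For $\xi\in D$, let $f_\xi$ be the system
\begin{gather*}
\Sigma(X(x^2,y),W)=0,\qquad \Sigma(Y(x,y^2),W')=0,\\
X=X_1X_2,\qquad X-Y=(x-y)GH,\\
G=X_1+yU,\qquad G=\xi X_1+(y-tx)V.
\end{gather*}
The first line is covered by our conventions, since each of the substitutions $x\mapsto x^2$ and $y\mapsto y^2$ makes $R$ a free algebra of rank $2$ over itself. Note that $0$ is a solution of $f_\xi$. For a finite set $J\subset\N$, put
$$\gamma_J(s)=\prod_{j\in J}(1+s^{2^j}).$$

\begin{lemma}\label{rigid}
For each $J$ there are a solution $u_J$ of $f_{\gamma_J(t)}$ and an integer $i(J)$ with the following property: if $f_\xi$ has a solution congruent to $u_J$ modulo $\m^{i(J)+1}$, then $\xi=\gamma_J(t)$.
\end{lemma}

\begin{proof}
Let $e=\deg\gamma_J$ and let $n>e$ be a power of $2$. Then $(1-s)\gamma_J$ divides $1-s^n$. We define $u_J$ by
$$X=x^n,\quad Y=y^n,\quad X_1=x^e,\quad X_2=x^{n-e},\quad G=x^e\gamma_J(y/x).$$
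The values of $H,U,V$ are the evident quotients. Those of $W,W'$ are given by Corollary \ref{cert} for $x^{2n},y^{2n}\in(x,y)^{2n}$.

Consider a solution of some $f_\xi$ which is close to $u_J$. The closeness required below does not depend on $\xi$, which occurs only in the last equation. Orders and initial forms are taken for the $(x,y)$-adic filtration.

By Corollary \ref{cert}, every monomial $x^ay^b$ of $X$ satisfies $2a+b\geq2n$. So the initial form of $X$ is $cx^n$, with $c$ a unit of $D$. Likewise that of $Y$ is $c'y^n$, and $c=c'$ because $x-y$ divides $X-Y$.

By closeness, the orders of $X_1,X_2,G,H$ are at most $e$, $n-e$, $e$, $n-1-e$. The second line of the system forces equality. Hence $X_1$ has initial form $c_1x^e$, with $c_1$ a unit. Since $G\equiv X_1\bmod y$, the initial form of $G$ is $c_1x^e\gamma(y/x)$, where $\gamma\in D[s]$ divides $1-s^n$ and $\gamma(0)=1$. There are finitely many such polynomials, and $\gamma$ is close to $\gamma_J$. So $\gamma=\gamma_J$.

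Finally, put $y=tx$ in the last equation and compare the coefficients of $x^e$. We get $c_1\gamma_J(t)=\xi c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $g$ is positive and non-decreasing. We construct two parameters with interlaced gaps, as in Erd\H os's decomposition of a real number into two Liouville numbers \cite{Er}.

Start with $J_1=J_2=\emptyset$ and $i_1=i(\emptyset)$. For $r=1,2,\dots$ in turn, choose $i_{r+1}>i_r$ with $i_{r+1}\geq i(J_{r+1})$. Then choose $j_r$, larger than the preceding ones, with $2^{j_r}\geq g(i_{r+1})$, and put $J_{r+2}=J_r\cup\{j_r\}$. Define
$$\xi_1=\prod_{r\text{ odd}}(1+t^{2^{j_r}}),\qquad \xi_2=\prod_{r\text{ even}}(1+t^{2^{j_r}}).$$
Let $f$ be the union, in disjoint sets of unknowns, of $f_{\xi_1}$, $f_{\xi_2}$ and the equation $t^{g(i_1)}Z=0$. By Lemma \ref{red}(ii), $\beta_f$ is at least the Artin function of each of the three.

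If $\epsilon\in\{1,2\}$ has the parity of $r$, then $\xi_\epsilon-\gamma_{J_r}(t)$ has valuation exactly $2^{j_r}$. So $f_{\xi_\epsilon}(u_{J_r})\equiv0\bmod\m^{2^{j_r}}$. By Lemma \ref{rigid}, no zero of $f_{\xi_\epsilon}$ is congruent to $u_{J_r}$ modulo $\m^{i_r+1}$. For $i_r\leq i\leq i_{r+1}$ this gives
$$\beta_f(i)\geq\beta_f(i_r)\geq2^{j_r}\geq g(i).$$
For $i\leq i_1$, the witness $Z=1$ gives $\beta_f(i)\geq g(i_1)\geq g(i)$.
\end{proof}

\begin{remark}
As series in $t$, $\xi_1$ and $\xi_2$ have coefficients $0$ and $1$. By \cite[Lemme 2.1]{Ro1}, the theorem therefore also holds over $\mathbb C\{T_1,\dots,T_N\}$ for $N\geq3$.
\end{remark}

\section{Artin function of a monomial over a non-reduced ring}

By \cite[Th\'eor\`eme 6.2]{Ro1}, the polynomial $XY+\sum h_jZ_j$ over $\OO_N$ has an affine bound when the ideal $(h_j)$ is radical. For primary ideals the situation is the opposite.

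\begin{theorem}\label{monomial}
There is an integer $N$ with the following property. For every field $\kk$ and every $g:\N\to\N$, there is a primary ideal $I=(h_j)$ of $\OO_N$ such that $A=\OO_N/I$ is Cohen--Macaulay of dimension $3$, and the Artin functions of $XY$ over $A$ and of $XY+\sum h_jZ_j$ over $\OO_N$ are at least $g(i)$ for all $i\geq2$.
\end{theorem}

\begin{proof}
Let $R=\OO_3$ and assume $g$ positive. By Theorem \ref{main} and Lemma \ref{red}(iii), there is a system $f=(f_l)$ over $R$, of bounded size and of degree at most $2$, with $\beta_f(i)\geq g(i+2)$. Let $n$ be its number of unknowns, and let $L=R^{n+1}$, with coordinates indexed from $0$.

Choose bilinear forms $b_l$ on $L$ with $b_l(u,u)=u_0^2f_l(u_1/u_0,\dots,u_n/u_0)$. Let $b:L\times L\to R^q$ be the bilinear map whose components are the $b_l$ and the forms $u_jv_k-u_kv_j$. If $b(u,v)=0$ and $u_0,v_0$ are units, then $v$ is a unit multiple of $u$, so $(u_j/u_0)_{j\geq1}$ is a zero of $f$.

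Define a graded commutative $R$-algebra $A=R\oplus A_1\oplus A_2$ by
\begin{gather*}
A_1=L\oplus L,\qquad A_2=\operatorname{Sym}^2L\oplus R^q,\\
(u,v)\cdot(u',v')=\big(uu',\ b(u,v')+b(u',v)\big).
\end{gather*}
It is free of bounded rank over $R$, and $A_{\rm red}=R$. So it has the required form.

Let $z$ be a witness for $\beta_f(i)\geq M:=g(i+2)$, and put $\tilde z=(1,z)\in L$. The elements $(\tilde z,0)$ and $(0,\tilde z)$ of $A_1$ have their product in $\m_A^M$. Suppose that $XY=0$, where $X,Y$ are congruent to these elements modulo $\m_A^{i+3}\subset\m_R^{i+1}A$. Their components of degree $1$, say $(u,v)$ and $(u',v')$, are nonzero. The equation in degrees $0$ and $1$ then shows that their components of degree $0$ vanish.

In degree $2$ we get $uu'=0$. As $u\ne0$, this gives $u'=0$, and then $b(u,v')=0$. Since $u\equiv v'\equiv\tilde z\bmod\m_R^{i+1}$, we obtain a zero of $f$ congruent to $z$, a contradiction. Thus $\beta_{XY}(i+2)\geq g(i+2)$. Finally, a witness for $XY$ over $A$ lifts to a witness for $XY+\sum h_jZ_j$ over $\OO_N$.
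\end{proof}

\section{Equations with polynomial coefficients}

From now on $\kk$ has characteristic zero. Put $\alpha_1(n)=2n$, and let $\alpha_{h+1}(n)$ be the value at $1$ of the $n$-th iterate of $\alpha_h$. Thus $\alpha_2(n)=2^n$, and $\alpha_3(n)$ is a tower of $n$ twos. This is the Ackermann hierarchy: every primitive recursive function is eventually smaller than some $\alpha_h$.

\begin{theorem}\label{ack}
There are polynomials $f$ with coefficients in $\Z[T_1,\dots,T_N]$ whose Artin functions over $\OO_N$ satisfy, for all large $i$:
\begin{enumerate}
\item[(i)] $\beta_f(i)\geq2^{ci}$ with $c>0$, for $N=4$;
\item[(ii)] $\beta_f(i)\geq\alpha_h(i)$, for $N=3h$ and any given $h\geq1$.
\end{enumerate}
\end{theorem}

\subsection{Iterating a relation}
A subset of $\OO_N^r$ is \emph{Diophantine} if it is a coordinate projection of the zero set of a system with coefficients in $\Z[T]$. A pair of series is \emph{regular for} two of the variables if, once the other variables are set to $0$, it generates an ideal of finite colength.

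Let $D=\kk[[t]]$, where $t$ is a nonempty tuple of variables, and let $R=D[[x,y,z]]$. Fix a Diophantine relation $\Gamma\subset D^r\times D^r$ and $c_0\in\Z[t]^r$. A \emph{chain of length $\ell$} is a sequence $c_0,c_1,\dots,c_\ell$ with $(c_j,c_{j+1})\in\Gamma$ for $j<\ell$.

\begin{lemma}\label{iter}
There are a Diophantine set $\Gamma^*\subset R^2\times R^r$ and a constant $\kappa$ such that:
\begin{enumerate}
\item[(a)] if $((a,b),c)\in\Gamma^*$ and $(a,b)$ is regular for $x,y$, then $c|_{x=y=z=0}$ is the end of a chain;
\item[(b)] if $c$ is the end of a chain of length $\ell\geq1$, then $((x^n,y^n),c)\in\Gamma^*$ for all $n\geq\kappa\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{First step:} we describe chains by difference equations in $D[s]$. Let $\sigma p(s)=p(s+1)$, and let $\Gamma$ be the projection of the zero set of $\gamma(c,c',u)$. Consider the following conditions on polynomials $\Pi,\nu$ and tuples of polynomials $\mathbf c,\mathbf u,\mathbf e$:
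\begin{gather*}
\sigma\nu=\nu,\quad\sigma\mathbf e=\mathbf e,\quad(s+1-\nu)\,\sigma\Pi=(s+1)\Pi,\quad\Pi\equiv1\bmod(s+1),\\
\gamma(\mathbf c,\sigma\mathbf c,\mathbf u)\equiv0\bmod\Pi,\quad\mathbf c\equiv c_0\bmod s,\quad\mathbf c\equiv\mathbf e\bmod(s-\nu).
\end{gather*}
In a solution, $\nu$ and $\mathbf e$ are constant and $\Pi\neq0$. Let $\ell=\deg\Pi$. The coefficient of $s^\ell$ in the third equation gives $\nu=\ell$. Then $(j-\ell)\Pi(j)=j\Pi(j-1)$, so $\Pi$ vanishes at $0,\dots,\ell-1$. Hence $\mathbf c(0),\dots,\mathbf c(\ell)=\mathbf e$ is a chain.

Conversely, a chain of length $\ell\geq1$ gives a solution: take for $\Pi$ a rational multiple of $s(s-1)\cdots(s-\ell+1)$, and find $\mathbf c,\mathbf u$ by interpolation.

By adding unknowns, we rewrite these conditions as finitely many equations of the forms
\begin{equation}\label{basic}
p_1+p_2=p_3,\quad p_1p_2=p_3,\quad p=\lambda\ \ (\lambda\in\Z[t]),\quad p=s,\quad p_2=\sigma p_1.
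\end{equation}
In the solution given by a chain of length $\ell\geq 1$, all degrees are $O(\ell)$.

\textbf{Second step:} we represent polynomials and $\sigma$ in $R$. Apply Section 3 over the base $D[[z]]$, with $\tau=z$, once in the coordinates $(x,y)$ and once in the coordinates $(x,y+z)$. This gives two free $R$-algebras $C,C'$, with ideals $\n,\n'$, and $C/(z)=C'/(z)$. Take as unknowns a triple $(P,Q,S)$ in $\n$ and a triple in $\n'$. Require that both satisfy $F=0$, that they agree modulo $z$, and that
$$a,b\in(P,Q,t,z)C.$$
If $(a,b)$ is regular for $x,y$, both triples are frames, of the same degree $d$. By Proposition \ref{key}(iii), the conditions $G\in(x,y)^d$ and $G'\in(x,y+z)^d$ are then expressed by equations that do not depend on $d$.

For $G\in(x,y)^d$, define $[G]\in D[s]$ by
$$G\equiv x^d\,[G](y/x)\mod(x,y,z)^{d+1}.$$
For $G_1,G_2\in(x,y)^d$, consider the condition
\begin{equation}\label{shift}
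\exists\,G'\in(x,y+z)^d,\qquad G'\equiv G_1\bmod z,\qquad G'\equiv G_2\bmod(z-x).
\end{equation}
Comparison of the terms of degree $d$ shows that it implies $[G_2]=\sigma[G_1]$. Conversely, it holds when $G_1,G_2$ are forms of degree $d$ in $D[x,y]$ with $[G_2]=\sigma[G_1]$: take $G'=G_1(x,y+z)$.

\textbf{Last step:} we translate \eqref{basic}. Introduce an unknown $H\in(x,y)^d$. Impose \eqref{shift} on $(H,H)$, and impose $P,Q\in(H,y,z,w+x)C$. The first condition gives $[H]\in D$. In $C/(y,z,w+x)=D[[x]]$, one of $P,Q$ is a unit times $x^d$, by Proposition \ref{key}(i). So the second condition makes $[H]$ a unit.

To each unknown $p$ of \eqref{basic} attach an unknown $G_p\in(x,y)^d$. Replace the five kinds of equations by
$$G_{p_1}+G_{p_2}=G_{p_3},\quad G_{p_1}G_{p_2}=G_{p_3}H,\quad G_p=\lambda H,\quad xG_p=yH,$$
and \eqref{shift} for $(G_{p_1},G_{p_2})$. Add the equations $G_{\mathbf e}=cH$. Together with the equations of the second step, this defines $\Gamma^*$.

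Under the hypothesis of (a), the polynomials $p=[G_p]/[H]$ solve \eqref{basic}, and $\mathbf e=c|_{x=y=z=0}$. This proves (a). For (b), take the solution of \eqref{basic} given by the chain, and a square $d=O(\ell)$ which bounds all its degrees. Use the standard frame of degree $d$, with rational coefficients, in both coordinate systems. Put $H=x^d$ and $G_p=x^dp(y/x)$. By Proposition \ref{key}(ii), $x^n,y^n\in(P,Q)$ for $n\geq2d+1$, so all the conditions hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ack}]
By Lemma \ref{red}(iv) it suffices to find systems. Note that a pair congruent to $(x^n,y^n)$ modulo $\m^{n+1}$ is regular for $x,y$.

(i) Take a single variable $t$, $\Gamma=\{(c,c^2)\}$ and $c_0=t$. Chains end at the elements $t^{2^\ell}\neq0$. Let $f$ be the system defining $\Gamma^*$, with $c$ replaced by $0$. For $\ell=\lfloor n/\kappa\rfloor\geq1$, part (b) of the lemma gives a solution of $f$ modulo $\m^{2^\ell}$ with $(a,b)=(x^n,y^n)$. By (a) it is a witness for $\beta_f(n)\geq2^\ell$.

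(ii) We construct Diophantine relations $\Gamma_h\subset\OO_{3h}^2\times\OO_{3h}^2$ with two properties:
\begin{enumerate}
\item[(A)] if the first pair is regular for $T_1,T_2$, so is the second;
\item[(B)] there is $n_h\geq1$ such that, for $n\geq n_h$, the pair $(T_1^n,T_2^n)$ is related to $(T_1^{n'},T_2^{n'})$ for some $n'\geq\alpha_h(n)$.
\end{enumerate}
Replacing the second pair by $(0,0)$ then gives the required system, as in (i).

For $\Gamma_1$ take the squaring relation $((a,b),(a^2,b^2))$. Given $\Gamma_h$, write $\OO_{3h+3}=\OO_{3h}[[x,y,z]]$. First apply Lemma \ref{iter} with $T_1,T_2,T_3$ as the three distinguished variables, to the squaring relation and the starting pair $(x,y)$. We obtain a relation which takes pairs regular for $T_1,T_2$ to pairs regular for $x,y$. For large $n$ it relates $(T_1^n,T_2^n)$ to $(x^m,y^m)$, where $m=2^{\lfloor n/\kappa'\rfloor}$ and $\kappa'$ is a constant.

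Next apply the lemma to $\Gamma_h$ and the starting pair $(T_1^{n_h},T_2^{n_h})$, obtaining $\Gamma_h^*$ and $\kappa$. Let $\Gamma_{h+1}$ be the composite of the two relations. Property (A) follows from (a). By (B) for $\Gamma_h$, some chain of length $n$ ends at $(T_1^{n'},T_2^{n'})$ with $n'\geq\alpha_{h+1}(n)$. Since $m\geq\kappa n$ for large $n$, property (B) follows from (b).
\end{proof}

\subsection{The upper bound}
The next statement comes from keeping track of the bounds in Artin's proof \cite[\S6]{Ar}, as is done in \cite{La} and, for $N\leq 2$, in \cite{Ro3,Ro4}.

\begin{proposition}\label{pr}
For each $N$ there is a primitive recursive function $b_N$ such that $\beta_f(i)\leq b_N(s)$ whenever $i\leq s$ and $f$ is a system in $\kk[T,X]$ of total degree at most $s$, with at most $s$ unknowns.
\end{proposition}

\begin{proof}
Here ``bounded'' means bounded by a primitive recursive function of $s$. The ideal $(f)$ has a primary decomposition in which the following are bounded: the number of components, the degrees of generators of the components and of their radicals, and an exponent $e$ with $\sqrt{(f)}^{\,e}\subset(f)$ (Hermann and Seidenberg; see \cite{Se} and \cite[Th\'eor\`eme 2.1]{Ro3}).

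We use induction on $N$, with $b_0=0$, and for fixed $N$ induction on $\dim\kk[T,X]/(f)$. The inner induction has at most $N+s+1$ steps, each using the same primitive recursive estimates, so its result is primitive recursive.

By Lemma \ref{primes} we may assume that $(f)=\p$ is a nonzero prime. If $\p\cap\kk[T]\neq0$, then by B\'ezout's inequality $\p$ contains a nonzero element of $\kk[T]$ of bounded degree, and this degree bounds $\beta_\p$. Otherwise let $h$ be the height of $\p$. By the Jacobian criterion, some $h$ of its generators $f_1,\dots,f_h$ have an $h\times h$ Jacobian minor $\delta\notin\p$ with respect to $X$. The primary decomposition of $(f_1,\dots,f_h)$ gives $q\notin\p$, of bounded degree, with $q\p\subset(f_1,\dots,f_h)$.

Let $n\geq i$ be the inductive bound for $\beta_{\p+(\delta q)}(i)$, and let $\p(u)\subset\m^M$ with $M>3n$. If $\ord(\delta q)(u)>n$ we are done. Otherwise, after a linear change of $T$, the series $\delta(u)^2$ is a unit times a Weierstrass polynomial $W$ in $T_N$ whose degree and order both equal some $r\leq2n$. Divide: $u=Wu^++u^-$ with $\deg_{T_N}u^-<r$.

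The conditions that $W$ divide $\delta(u^-)^2$ and all the $f_j(u^-)$ form a system over $\kk[T_1,\dots,T_{N-1}]$ in the coefficients of $W$ and $u^-$. Its degree and number of unknowns are bounded, and it is satisfied to order $M-r$. So if $M$ exceeds a bounded quantity, it has a solution $(W',u'^-)$ congruent to $(W,u^-)$ modulo $\m^{3n+1}$.

Put $u'=W'u^++u'^-$. Then $W'$ divides $\delta(u')^2$, and both have order $r$, so they are associates. Hence $f_j(u')\in\delta(u')^2\m^{n+1}$. Tougeron's implicit function theorem \cite[Lemma 5.11]{Ar} gives a zero $\bar u\equiv u'\bmod\m^{n+1}$ of $f_1,\dots,f_h$. Since $q(\bar u)\neq0$, it is a zero of $\p$.
\end{proof}

\begin{remark}
By Theorem \ref{ack}, no such bound is primitive recursive in the pair $(N,s)$. So Lascar's recursive bound cannot be made primitive recursive.
\end{remark}

\section{Artin functions in two variables}

In this section $R=\kk[[x,y]]$, with $\kk$ of characteristic zero.

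\subsection{A bound for arbitrary coefficients}

\begin{theorem}\label{upper}
The Artin function of every ideal of $R[X]$ is bounded by an iterate of $i\mapsto2^i$. In particular it is eventually smaller than $\alpha_3$.
\end{theorem}

We shall lift an approximate solution to a resolution of singularities, by removing approximate common factors from its homogeneous coordinates. The first lemma detects these factors. It is akin to the relation between common factors and constant stretches of Hilbert functions in \cite{Ia}.

\begin{lemma}\label{gcd}
Let $\mathfrak a$ be an ideal of $R$ with $\dim_\kk R/(\mathfrak a,x)\leq n$, and let $\lambda\geq1$. Then either $\m^{n^2\lambda}\subset\mathfrak a$, or $\mathfrak a\subset(h,x^\lambda)$ for a distinguished polynomial $h\in\kk[[x]][y]$ with $1\leq\deg h\leq n$.
\end{lemma}

\begin{proof}
As a $\kk[[x]]$-module, $B=R/\mathfrak a$ is a direct sum of at most $n$ cyclic modules, of lengths $a_j\leq\infty$. If all $a_j\leq n\lambda$, then $x^{n\lambda}\in\mathfrak a$. Since $\m^n\subset(\mathfrak a,x)$, the first alternative holds.

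Otherwise the increasing list formed by $0$ and the $a_j$ has a gap of length at least $\lambda$, starting at some finite value $b$. Then $x^bB/x^{b+\lambda}B$ is free over $\kk[[x]]/(x^\lambda)$, of some rank $e$ with $1\leq e\leq n$. It is also a cyclic $R$-module $R/\mathfrak b$, with $\mathfrak a\subset\mathfrak b$. As $R/(\mathfrak b,x)=\kk[[y]]/(y^e)$, the elements $1,\dots,y^{e-1}$ form a basis. So $\mathfrak b=(h,x^\lambda)$ with $h$ distinguished of degree $e$.
\end{proof}

The second lemma is a form of Elkik's Newton method \cite{El}. To use regularity in place of smoothness over $R$, we let $x$ and $y$ move too, and correct by an automorphism. Such a correction appears in an example of \cite{Ro4}.

\begin{lemma}\label{newton}
Let $Z=(Z_1,\dots,Z_s)$ and let $\q$ be an ideal of $R[X,Z]$ such that $\Spec R[X,Z]/\q$ is regular outside $\{Z=0\}$. There is a constant $c$ with the following property. If $L\geq1$, $\m^L\subset(v_1,\dots,v_s)$ and $\q(u,v)\subset\m^{cL}$, then $\q$ has a zero congruent to $(u,v)$ modulo $\m^L$.
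\end{lemma}

\begin{proof}
Let $\nabla$ be the gradient with respect to all the $\nu$ variables $x,y,X,Z$. At each prime $\mathfrak P$ of $R[X,Z]$, the gradients of a regular system of parameters are independent over the residue field. Indeed, this holds for the primes of $R$, because an irreducible series does not divide both its partial derivatives. One then applies the usual Jacobian criterion in the fibre over $\mathfrak P\cap R$.

It follows that $\nabla:\q/\q^2\to(R[X,Z]/\q)^\nu$ has a left inverse once $Z_j$ is inverted. Clearing denominators, we find $a\geq1$ and vectors $\theta_j$ with entries in $\q$ such that
\begin{equation}\label{split}
Z_j^a\,q\equiv\nabla q\cdot\theta_j\mod\q^2\qquad(q\in\q,\ 1\leq j\leq s).
\end{equation}
Put $c=6as$ and $b=asL$, so that $\m^b\subset(v_1^a,\dots,v_s^a)$. We evaluate elements of $R[X,Z]$ at points $\xi$ with $\nu$ coordinates. The first two coordinates lie in the maximal ideal and are substituted for $x,y$.

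Let $\bar R$ be a quotient of $R$ and $\pi$ a non-zerodivisor in its maximal ideal. Suppose that a point $\xi$ over $\bar R$ satisfies $\pi^b\in(Z_j^a(\xi))_j$ and $\q(\xi)\subset(\pi^M)$, with $M>2b$. Take the corresponding combination of the relations \eqref{split} and divide by $\pi^b$. This gives a vector $\eta\equiv0\bmod\pi^{M-b}$ with
$$q(\xi)\equiv\nabla q(\xi)\cdot\eta\mod\pi^{2M-b}\qquad(q\in\q).$$
By Taylor's formula $\q(\xi-\eta)\subset(\pi^{2M-2b})$, and $2M-2b>M$. The condition on $\pi^b$ persists because $M-b>b$. Iterating, we get an exact zero congruent to $\xi$ modulo $\pi^{M-b}$.

Start from $\xi=(x,y,u,v)$, for which $\q(\xi)\subset(x^{3b},y^{3b})$. Apply the above in $R/(x^{3b})$ with $\pi=y$ and $M=3b$, and lift the correction to a multiple of $y^{2b}$. At the new point $\q$ takes values in $(x^{3b})$, and the ideal $(Z_j^a)_j$ still contains $\m^b$ by Nakayama's lemma. Apply the above again in $R$ with $\pi=x$. We obtain a zero $(x',y',u',v')\equiv\xi\bmod\m^{2b}$.

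The $\kk$-automorphism $\rho$ of $R$ sending $(x,y)$ to $(x',y')$ is the identity modulo $\m^{2b}$. The required zero is $(\rho^{-1}u',\rho^{-1}v')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The unit ideal has Artin function $0$. By Noetherian induction and Lemma \ref{primes}, it suffices to treat a prime $\p$, assuming the result for all larger ideals.

By Hironaka's theorem \cite{Hi}, an integral scheme of finite type over $R$ has a nonzero ideal, supported on its singular locus, whose blow-up is regular. Let $(g_1,\dots,g_s)$ be such an ideal for $\Spec R[X]/\p$. Write its Rees algebra as $R[X,Z]/\q$, with $Z_j$ corresponding to $g_j$. Then $\q$ is homogeneous in $Z$, it contains $\p$, and $\q(X,g(X))\subset\p$. Outside $\{Z=0\}$, the spectrum of the Rees algebra is a $\mathbb G_m$-bundle over the blow-up, so Lemma \ref{newton} applies. Enlarge its constant $c$ so that it also bounds the $Z$-degrees of a set of homogeneous generators of $\q$.

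Fix $i$, and define
$$M_0=c(i+1),\qquad M_n=cn^2(M_{n-1}+cn).$$
We claim that if $\q(u,v)\subset\m^{M_n}$ and $\dim_\kk R/(v,x)\leq n$, then $\p$ has a zero congruent to $u$ modulo $\m^{i+1}$.

For $n=0$ this is Lemma \ref{newton} with $L=i+1$. For $n\geq1$, apply Lemma \ref{gcd} to the ideal $(v)$, with $\lambda=M_{n-1}+cn$. In the first case Lemma \ref{newton}, with $L=n^2\lambda$, proves the claim. In the second, $v\equiv hv'\bmod x^\lambda$ and $\dim_\kk R/(v',x)\leq n-1$. For a homogeneous generator $q$ of degree $e\leq c$ we have $h^eq(u,v')\in\m^\lambda$. As $\ord h\leq n$, it follows that $\q(u,v')\subset\m^{M_{n-1}}$. The claim follows by induction.

Now let $n=\beta_{\p+(g)}(i)$ and suppose that $\p(u)\subset\m^{M_n}$; note that $M_n>n$. If all the $g_j(u)$ lie in $\m^{n+1}$, the definition of $n$ gives the required zero. Otherwise, after a linear change of $x,y$ we have $\dim_\kk R/(g(u),x)\leq n$. This change does not affect the property stated in Lemma \ref{newton}, so the claim applies with $v=g(u)$. Since $M_n\leq2cn^2M_{n-1}$, we obtain
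\begin{equation}\label{bound}
\beta_\p(i)\leq c\,(i+1)(2c)^n(n!)^2,\qquad n=\beta_{\p+(g)}(i).
\end{equation}
This completes the induction.
\end{proof}

\begin{remark}
Suppose that $\p\subset(X)$ and that $\Spec R[X]/\p$ is regular outside $\{X=0\}$. Then $\p+(g)$ contains a power of $(X)$. If $u\not\equiv0\bmod\m^{i+1}$, the claim therefore applies with $n=O(i)$. This gives $\beta_\p(i)\leq i^{O(i)}$, whereas the bound of \cite{Ro4} for isolated singularities is doubly exponential.
\end{remark}

\subsection{Polynomial growth of any degree}

\begin{theorem}\label{lower}
For every $r\geq1$ there is a polynomial with coefficients in $\Z[x,y]$ whose Artin function over $R$ is at least $(i/4)^r$ for all $i\geq4$.
\end{theorem}

Let $E$ now be the curve $V^2=U^3+U+1$, with origin $o$. Its $j$-invariant $6912/31$ is not an integer, so its geometric endomorphism ring is $\Z$. The point $(0,1)$ has infinite order by the Nagell--Lutz theorem, since its double has abscissa $1/4$.

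Put $\Phi(u,v)=v(u^3+uv^2+v^3)$. For $d=m^2\geq1$, multiplication by $m$ acts on $U=u/v$ by a quotient $P_d/Q_d$ of coprime forms of degree $d$ in $\Q[u,v]$, given by the division polynomials (see \cite{Si}). We have
$$P_d=u^d+\cdots,\qquad Q_d=d\,u^{d-1}v+\cdots,\qquad Q_d(0,1)\neq0,$$
where the dots are terms of higher degree in $v$. Moreover $\Phi(P_d,Q_d)=\Phi(u,v)S_d^2$ for a form $S_d$, because the quotient is the square of a rational function and $\Phi$ is squarefree. As in \cite{De}, we shall recover $m$ from the behaviour of a point near $o$.

\begin{lemma}\label{amp}
Let $n\geq2$ be even, let $d\geq1$ be an integer, and let $a\equiv x^n+y^n\bmod\m^{n+1}$. Let $P,Q,S\in R$ satisfy $\Phi(P,Q)=\Phi(y,a)S^2$. Suppose that on the axis $x=0$ the series $P$ has order $d$, and that the restriction of $yQ/(aP)$ to this axis takes the value $d$ at the origin. Then $Q(x,0)$ has order $nd$.
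\end{lemma}

\begin{proof}
We may assume $\kk$ algebraically closed. The series $\Delta=\Phi(y,a)$ is reduced. It has $n$ smooth branches with distinct tangents, all different from $y=0$, and three branches $y=e_jx^n+\cdots$, where the $e_j$ are the roots of $U^3+U+1$. So $B=R[\sqrt\Delta]$ is a normal local domain. Over its fraction field, $E$ has the points
$$\pi=(y/a,\ \sqrt\Delta/a^2),\qquad\psi=(P/Q,\ S\sqrt\Delta/Q^2).$$
The involution of $B$ over $R$ sends each of them to its opposite.

Blow up the origin of $\Spec R$, and then $n-1$ successive points on the strict transform of $y=0$. The exceptional curve $L_j$, for $1\leq j\leq n$, corresponds to the weights $(1,j)$ on $(x,y)$. The total transform of $\Delta$ has normal crossings, and has multiplicity $n+3j$ along $L_j$. The normalized double cover has only ordinary double points. Resolving them gives a resolution $\XX\to\Spec B$.

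The cover is ramified along $L_1$, since $n+3$ is odd. For $1<j<n$, the curve $L_j$ meets only two other components. So all the exceptional curves of $\XX$ are rational except the one above $L_n$, which $\pi$ maps isomorphically to $E$.

By Theorem \ref{ext}, $\pi$ and $\psi$ are morphisms $\XX\to E$. There is $m\in\Z$ such that $\varepsilon=\psi-m\pi$ is constant on the curve above $L_n$. It is then constant on the whole exceptional fibre, which is connected. Hence $\varepsilon$ maps $\XX$ into an affine open subset of $E$. Since $H^0(\XX,\OO_\XX)=B$, we get $\varepsilon\in E(B)$.

Now restrict to $x=0$, by a homomorphism $B\to\kk[[y^{1/2}]]$. The abscissas of $\pi$ and $\psi$ have poles, so $\pi$, $\psi$ and $\varepsilon$ all reduce to $o$. Let $\zeta=U/V$. It is an odd local parameter at $o$, and $U\zeta^2$ takes the value $1$ at $o$. The element $\zeta(\varepsilon)$ of $B$ is anti-invariant, so it lies in $\sqrt\Delta\,R$. On $x=0$ it therefore has order at least $(n+3)/2$, whereas $\zeta(\pi)$ has order $(n-1)/2$. By the formal group law, $\zeta(\psi)/\zeta(\pi)$ takes the value $m$ at $y=0$. Squaring gives $d=m^2$.

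Since $\varepsilon=o$ on the exceptional fibre, $\psi=m\pi$ above $L_n$. The initial forms of $P$ and $Q$ for the weights $(1,n)$ are therefore $hP_d(y,x^n)$ and $hQ_d(y,x^n)$, for some weighted homogeneous polynomial $h\ne0$. But $P$ contains the monomial $y^d$, of weight $nd$. So $h$ is constant, and we conclude because $Q_d(0,1)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Put $(x_j,y_j)=(x,y)$ for $j$ odd and $(x_j,y_j)=(y,x)$ for $j$ even, and put $q_0=y$. Take unknowns $a$ and $p_j,q_j,s_j,u_j,v_j$ for $1\leq j\leq r$, subject to
\begin{gather*}
\Phi(p_j,q_j)=\Phi(y_j,a)s_j^2,\\
p_j\equiv u_jq_{j-1}\bmod x_j,\qquad y_jq_j\equiv v_j\,a\,p_j\bmod x_j,
\end{gather*}
and to the final condition $q_r\equiv0\bmod y_r$.

Let $n\geq4$ be an even square. Set $a=x^n+y^n$ and $(p_j,q_j,s_j)=(P_d,Q_d,S_d)(y_j,a)$ with $d=n^{j-1}$. Then $q_j$ has order $n^j$ modulo $y_j$. All the conditions but the last hold exactly, for suitable units $u_j$ and suitable $v_j$ with $v_j(0)=n^{j-1}$. The last holds modulo $\m^{n^r}$.

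In an exact solution congruent to this one modulo $\m^{n+1}$, the $u_j$ are units and $v_j(0)=n^{j-1}$. By Lemma \ref{amp} and induction on $j$, the series $q_j$ has order $n^j$ modulo $y_j$. This contradicts the final condition. So the Artin function is at least $n^r$ at $n$. Every interval $[i/4,i]$ with $i\geq4$ contains an even square, and Lemma \ref{red}(iv) turns the system into one polynomial.
\end{proof}

\begin{remark}
We do not know whether each Artin function in two variables is bounded by some polynomial, nor whether Theorem \ref{upper} holds in positive characteristic. The exact growth for the particular polynomial $X_1X_2-X_3X_4$ is not determined here.
\end{remark}

\end{document}
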